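\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Critical points and nodal domains in generic planar domains]{Critical points and nodal domains of Dirichlet eigenfunctions in generic planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no function of the eigenvalue bounds the number of critical points of Dirichlet eigenfunctions in smooth planar domains, even asymptotically for a fixed domain. Any prescribed growth rate is exceeded, along simple eigenvalues, on a Baire generic domain bounded by two strictly convex curves. We also prove that a generic smooth strictly convex domain has eigenfunctions which reproduce a given solution of the Helmholtz equation outside a thin boundary layer. It follows that Courant's nodal domain bound has the right order for a generic convex domain. The exponent $\sqrt\lambda$ in the doubling inequality for the gradient is attained generically as well.
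\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the critical points and the nodal domains of Dirichlet eigenfunctions
\begin{equation}
\left\{
\begin{array}{ll}
-\triangle e_\lambda=\lambda e_\lambda \quad &\mbox{in } \Omega,\\
e_\lambda=0 \quad &\mbox{on } \partial\Omega,
\end{array}
\right. \label{diri}
\end{equation}
where $\Omega\subset\mathbb R^2$ is a fixed smooth bounded domain and $\lambda\to\infty$. Eigenfunctions are real valued and are not normalized.

We begin with what is known about critical sets. Donnelly and Fefferman \cite{DF}, \cite{DF1} used doubling inequalities to bound the measure of nodal sets on real analytic manifolds by $C\sqrt\lambda$. Bakri \cite{B} extended this method to gradients on closed manifolds. Zhu \cite{Zh} treated Dirichlet eigenfunctions. He obtained doubling inequalities for $\nabla e_\lambda$ with constant $e^{C\sqrt\lambda}$ and, on analytic $n$-manifolds with boundary, the bound
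\begin{equation}
H^{n-1}(\{\nabla e_\lambda=0\})\leq C\sqrt\lambda. \label{zhu}
\end{equation}
The estimate (\ref{zhu}) sees only the hypersurface part of the critical set. Eigenfunctions are typically Morse functions \cite{U}, and then the problem, which goes back to Yau \cite{Y}, is to count the critical points. For lower bounds see Jakobson and Nadirashvili \cite{JN} and the recent work of Gu and Yau \cite{GY}.

For upper bounds, the comparison of $e_\lambda$ with a polynomial of degree $\sqrt\lambda$ and B\'ezout's theorem suggest at most $C\lambda$ isolated critical points in dimension two; see Zelditch's survey \cite{Z}. This is correct if shallow oscillations are discarded \cite{PS}, \cite{BP}. For the actual count, Buhovsky, Logunov and Sodin \cite{BLS} found a smooth metric on the torus with a sequence of eigenfunctions having infinitely many isolated critical points. Related examples are in \cite{BCH} and \cite{EP}. In \cite{BLS} the metric is made to oscillate exactly where the critical points are to appear. Nothing of this kind can be done in a planar domain, where the equation has constant coefficients and the eigenfunctions are real analytic. We show that the B\'ezout prediction nevertheless fails there, by an arbitrarily large margin and for generic domains.

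Let $\mathcal C$ be the space of bounded convex planar domains whose boundary is $C^\infty$ and has positive curvature. Let $\mathcal A$ be the space of domains $D\setminus\overline K$ with $D,K\in\mathcal C$ and $\overline K\subset D$. We give both spaces the $C^\infty$ topology. Support functions identify them with open subsets of Fr\'echet spaces, so they are Baire spaces. A statement holds for a \emph{generic} domain if it holds on a countable intersection of open dense sets.

\begin{theorem}\label{th1}
Let $\omega:[0,\infty)\to[0,\infty)$ be any nondecreasing function. A generic $\Omega\in\mathcal A$ has simple eigenvalues $\lambda_j\to\infty$ with eigenfunctions $e_j$ such that $e_j$ has at least $\omega(\lambda_j)$ nondegenerate local maxima, and $\{e_j>1\}$ has at least $\omega(\lambda_j)$ connected components.
\end{theorem}

The first step in the proof is of independent interest. It shows that, away from the boundary, eigenfunctions of a generic convex domain can be prescribed.

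\begin{theorem}\label{th2}
Let $W$ be a real solution of $\triangle W+W=0$ in $\mathbb R^2$ with at most polynomial growth. A generic $\Omega\in\mathcal C$ has simple eigenvalues $\lambda_j\to\infty$ with eigenfunctions $e_j$ such that
\begin{equation}
\big|e_j(p)-W(\sqrt{\lambda_j}\,p)\big|<\lambda_j^{-j}\qquad\mbox{for all } p\in\Omega \mbox{ with }\dist(p,\partial\Omega)\geq\lambda_j^{-1/4}. \label{univ}
\end{equation}
\end{theorem}

The closest results known to us are the inverse localization theorems for round spheres and certain flat tori \cite{EPT}. They rely on large multiplicities and approximate $W$ on a bounded number of wavelengths. In Theorem \ref{th2} the eigenvalues are simple and the approximation holds on almost all of $\Omega$.

Next we turn to nodal domains. Let $\nu_n$ be the number of nodal domains of the $n$-th eigenfunction. Courant's theorem gives $\nu_n\leq n$, and Pleijel \cite{Pl} proved that $\limsup\nu_n/n<0.692$. Polterovich \cite{P} conjectured that the best constant is $2/\pi$, the value for a rectangle. In the literature known to us, $\limsup\nu_n/n$ has been shown to be positive only in special cases, where the variables separate or the multiplicities are large; see \cite{P}, \cite{Bo}, \cite{NS}. Without such structure even the unboundedness of $\nu_n$ is delicate \cite{JZ}.

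\begin{theorem}\label{th3}
For a generic $\Omega\in\mathcal C$,
\begin{equation*}
\limsup_{n\to\infty}\frac{\nu_n}{n}\geq\frac{\sqrt3}{2\pi}=0.275\ldots,
\end{equation*}
and this lower bound holds along a sequence of simple eigenvalues.
\end{theorem}

The same construction shows that the interior doubling inequality for the gradient in \cite{Zh} cannot be improved for a generic convex domain. Let $R(\Omega)$ denote the inradius.

\begin{theorem}\label{th4}
A generic $\Omega\in\mathcal C$ has simple eigenvalues $\lambda_j\to\infty$, eigenfunctions $e_j$ and discs $\mathbb B_{2\varrho_j}(p_j)\Subset\Omega$ such that
\begin{equation}
\|\nabla e_j\|_{L^\infty(\mathbb B_{2\varrho_j}(p_j))}>e^{R(\Omega)\sqrt{\lambda_j}/4}\,\|\nabla e_j\|_{L^\infty(\mathbb B_{\varrho_j}(p_j))}. \label{doub}
\end{equation}
\end{theorem}

The idea is to construct the solution first and to take its nodal curves as the boundary. A convex curve carries the classical whispering gallery modes \cite{KR}, \cite{BB}, \cite{L}, which are negligible outside a thin layer. We add to a prescribed wave a very large multiple of such a mode. After finitely many corrections the sum vanishes on a curve close to the given one, while in the interior only the prescribed wave is visible. For Theorem \ref{th1} the wave is chosen to have a closed curve of maxima, a quarter of a wavelength from the inner boundary. This is a free boundary problem. Since it is solved exactly, the curve can be broken into any number of critical points without changing the eigenvalue. The idea of producing many critical points by a tiny oscillation of a degenerate configuration comes from \cite{BLS}, where it is attributed to Nazarov.

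\begin{remark}
The theorems concern Baire generic domains and sparse sequences of eigenvalues. We prove nothing for analytic boundaries. The hole in Theorem \ref{th1} is essential for our method, because in a simply connected domain a closed critical curve would bound a solution of Schiffer's overdetermined problem. We do not know whether a B\'ezout bound holds in convex planar domains.
\end{remark}

The paper is organized as follows. In Section 2 we adjust the outer boundary. Theorems \ref{th2}, \ref{th3} and \ref{th4} are proved in Section 3. In Section 4 we construct the critical curve near the inner boundary, and in Section 5 we prove Theorem \ref{th1}. Section 6 contains the construction of the whispering gallery modes.

Throughout, $k=\sqrt\lambda$ is large, and a \emph{solution} is a real solution of $\triangle u+k^2u=0$. The letters $C,C_1,c_0$ denote positive constants. They may depend on the fixed domains and on the fixed integers $r,B,N$, but not on $k$. We write $O(k^{-\infty})$ for a quantity which is $O(k^{-n})$ for every $n$.

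\section{Perturbation of the outer boundary}
Fix $D\in\mathcal C$. Let $d$ be the signed distance to $\partial D$, positive in $D$. Near $\partial D$ let $s$ be the arclength parameter of the nearest boundary point. We also use the rescaled coordinates $\sigma=ks$, $\tau=kd$. The following lemma is classical, and we prove it in Section 6 in the form needed here.

\begin{lemma}\label{wg}
There are numbers $k=k_m$, comparable to $m$, and real smooth functions $u^0=u^0_m$ on $\{d>-3/k\}$ with the following properties as $m\to\infty$.
\begin{enumerate}
\item $(\triangle+k^2)u^0=O(k^{-\infty})$ with all derivatives.
\item $u^0=O(k^{-\infty})$ on $\{d\geq k^{-1/2}/2\}$.
\item For $|\tau|\leq1$ we have $ku^0=\tau F(\sigma,\tau)$, where each derivative of $F$ is bounded uniformly in $m$. Moreover $F(\sigma,0)=b(\sigma)\cos\Theta(\sigma)$, where $b\geq c_0$, $\Theta'\to1$ uniformly, and $\Theta$ increases by $2\pi m$ along $\partial D$.
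\end{enumerate}
\end{lemma}

Let $\sigma_1,\dots,\sigma_{2m}$ be the zeros of $F(\cdot,0)$. They are simple, and their spacing tends to $\pi$. At these points other nodal lines of $u^0$ cross $\partial D$. A perturbation will usually open the crossings and destroy the nodal curve $\partial D$. The next lemma shows that this is the only obstruction. All norms in it refer to the variables $(\sigma,\tau)$.

\begin{lemma}\label{cross}
Let $r\geq2$. There is $\varepsilon_0>0$, independent of $m$, with the following property. Let $E$ be smooth on $\{|\tau|\leq1/2\}$ with $\|E\|_{C^{r+2}}\leq\varepsilon_0$. Then $v=\tau F+E$ has exactly one critical point in a neighborhood of fixed size of each $(\sigma_i,0)$. The critical value $\mathcal V_i(E)$ depends continuously on $E$, and
\begin{equation}
\mathcal V_i(E)=E(\sigma_i,0)+O(\|E\|^2_{C^1}). \label{value}
\end{equation}
If $\mathcal V_i(E)=0$ for all $i$, then $v$ vanishes on a smooth closed curve $\tau=\tilde\psi(\sigma)$ with $\|\tilde\psi\|_{C^r}\leq C\|E\|_{C^{r+2}}$.
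\end{lemma}

\begin{proof}
Put $\eta=F$. In a neighborhood of fixed size of $(\sigma_i,0)$, the pair $(\eta,\tau)$ is a coordinate system with uniform bounds, and $v=\eta\tau+E$. The equation $(\eta,\tau)=-(E_\tau,E_\eta)$ for critical points has a unique solution $(\eta_0,\tau_0)=O(\|E\|_{C^1})$, by the contraction principle. This gives the continuity and (\ref{value}).

Suppose that the critical value is zero. Set $\eta'=\eta-\eta_0$ and $\tau'=\tau-\tau_0$. By Taylor's formula,
$$v=\eta'\tau'+E_1\eta'^2+E_2\eta'\tau'+E_3\tau'^2,$$
with smooth functions $E_j$ satisfying $\|E_j\|_{C^r}\leq C\|E\|_{C^{r+2}}$. On $\tau'=z\eta'$ we have $v=\eta'^2(z+E_1+E_2z+E_3z^2)$. By the implicit function theorem the last factor vanishes on a smooth graph $z=z(\eta')$ with $\|z\|_{C^r}\leq C\|E\|_{C^{r+2}}$. Thus $v$ vanishes on $\tau=\tau_0+\eta'z(\eta')$. This is a graph over $\sigma$ with the required bound.

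When $\sigma$ stays a fixed distance away from all $\sigma_i$, the derivative $\partial_\tau(\tau F)$ is bounded away from zero for small $|\tau|$. There $v$ has a unique small zero $\tau=\tilde\psi(\sigma)$, with the same bound. By uniqueness the local graphs agree on the overlaps.
\end{proof}

We now show that any wave of polynomial size can be made to satisfy the Dirichlet condition on a nearby curve, by adding a solution which is negligible in the interior. We let the wave depend on the correction, as this is needed for Theorems \ref{th1} and \ref{th4}.

\begin{proposition}\label{outer}
Let $r\geq2$ and $B,N\geq1$ be integers. For all large $m$, with $k=k_m$, there are a closed cube $\mathcal Q\subset\mathbb R^{2m}$ and solutions $h_c$ on $\{d>-k^{-2}/2\}$, depending affinely on $c\in\mathcal Q$, such that
\begin{equation}
|h_c|\leq k^{-N}\qquad\mbox{on } \{d\geq k^{-1/2}/2\}, \label{small}
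\end{equation}
and the following holds. Let $w_c$, $c\in\mathcal Q$, be solutions on $\{|d|<1/k\}$ with $|w_c|\leq k^B$, depending continuously on $c$ in the uniform norm. Then there are $c\in\mathcal Q$ and $D'\in\mathcal C$ with
$$\partial D'=\{d=\psi(s)\},\qquad \|\psi\|_{C^r}\leq k^{-3},$$
such that $h_c+w_c$ vanishes on $\partial D'$ and does not vanish identically near $\partial D'$.
\end{proposition}

\begin{proof}
We first turn $u^0$ into an exact solution. Let $\zeta$ be smooth, with $\zeta=1$ on $[-1,\infty)$ and $\zeta=0$ on $(-\infty,-2]$. Let $Y_\ell$ be the Bessel functions of the second kind. The fundamental solution $\Phi_k=\frac14Y_0(k|\cdot|)$ of $\triangle+k^2$ is bounded in $L^1_{loc}$, uniformly for $k\geq1$. Hence
$$h^0=u^0-\Phi_k*\big(\zeta(kd)(\triangle+k^2)u^0\big)$$
is a solution on $\{d>-1/k\}$, and $h^0-u^0=O(k^{-\infty})$ with all derivatives.

Next we construct solutions concentrated at the crossings. Put
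$$\delta=k^{-2},\qquad \ell=B+N+3,\qquad T=2B+2r+20.$$
Let $p_i\in\partial D$ be the point with coordinate $\sigma_i$. Let $q_i$ be the point on the outer normal at $p_i$ at distance $\delta$. Define
$$Z_i(p)=\frac{Y_\ell(k|p-q_i|)}{Y_\ell(k\delta)}\cos\ell\vartheta_i,$$
where $\vartheta_i$ is the angle from $p_i-q_i$ to $p-q_i$. This is a solution away from $q_i$, and $Z_i(p_i)=1$. We have $|Y_\ell(z)|\leq C(1+z^{-\ell})$ for $z>0$, and $|Y_\ell(z)|\geq c_0z^{-\ell}$ for small $z>0$. Therefore
\begin{equation}
|Z_i|\leq C\ \mbox{ if }|p-q_i|\geq\delta/4,\qquad |Z_i|\leq Ck^{-\ell}\ \mbox{ if }|p-q_i|\geq1/k. \label{Zi}
\end{equation}
Set
$$h_c=k^Th^0+\sum_{i=1}^{2m}c_iZ_i,\qquad \mathcal Q=\{c: |c_i|\leq k^{B+1}\mbox{ for all }i\}.$$
On $\{d\geq k^{-1/2}/2\}$, Lemma \ref{wg} and (\ref{Zi}) give $|h_c|\leq O(k^{-\infty})+Ck^{B+2-\ell}$. This proves (\ref{small}).

On $\{|\tau|\leq1/2\}$ define
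$$E_c=k(h^0-u^0)+k^{1-T}\Big(w_c+\zeta(4d/\delta)\sum_ic_iZ_i\Big).$$
Then $k^{1-T}(h_c+w_c)=\tau F+E_c$ where $d\geq-\delta/4$. By interior estimates, the derivatives of order $j$ in $(\sigma,\tau)$ of $w_c$ are $O(k^B)$, and those of $\zeta(4d/\delta)Z_i$ are $O(k^j)$. Hence
\begin{equation}
\|E_c\|_{C^j}\leq Ck^{B+j+3-T},\qquad j\leq r+2. \label{Ec}
\end{equation}
So Lemma \ref{cross} applies. Since $|p_i-q_j|\geq1/k$ for $i\neq j$, the estimates (\ref{value}), (\ref{Zi}) and (\ref{Ec}) yield
$$k^{T-1}\mathcal V_i(E_c)=c_i+O(k^B)+O(k^{B+2-\ell})+O(k^{2B+7-T})=c_i+O(k^B).$$
Thus $c\mapsto\big(c_i-k^{T-1}\mathcal V_i(E_c)\big)_i$ is a continuous map of $\mathcal Q$ into itself. At a Brouwer fixed point all the critical values vanish.

Lemma \ref{cross} now gives a nodal curve $d=\psi(s)=k^{-1}\tilde\psi(ks)$ of $\tau F+E_c$, with
$$\|\psi\|_{C^r}\leq Ck^{B+2r+4-T}\leq k^{-3}.$$
This curve lies in $\{d>-\delta/4\}$ and has positive curvature. Finally, $\tau F+E_c$ does not vanish identically near it, by (\ref{Ec}) and Lemma \ref{wg}.
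\end{proof}

\section{Nodal domains and doubling inequalities}
Proposition \ref{outer} produces eigenfunctions on a dense set of domains. To pass to open sets we have to make the eigenvalue simple without losing the eigenfunction.

Call $(\Omega,\lambda,e)$ a \emph{triple} if $e\not\equiv0$ solves (\ref{diri}). Triples converge if the domains converge in $C^\infty$, the eigenvalues converge, and the eigenfunctions converge in $C^2$ on compact subsets of the limit domain. A property of triples is \emph{stable} if it passes to all nearby triples. The next lemma is a variant of the transversality arguments in \cite{U} and \cite{CdV}.

\begin{lemma}\label{select}
Let $\mathcal X$ be $\mathcal C$ or $\mathcal A$, and let $\mathcal P$ be a stable property. Suppose that the domains which carry a triple with $\mathcal P$ are dense in $\mathcal X$. Then the domains which carry a triple with $\mathcal P$ and with simple eigenvalue form an open dense set.
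\end{lemma}

\begin{proof}
A simple eigenvalue stays simple under small deformations, and its eigenfunction can be chosen continuously. This gives openness. For density it suffices to approximate any triple $(\Omega,\lambda,e)$ of multiplicity $n\geq2$ by triples of smaller multiplicity.

We may assume that $e=e_1$, where $e_1,\dots,e_n$ is an orthonormal basis of the eigenspace. Let $f_i=\partial_\nu e_i$. No nontrivial combination of the $f_i$ vanishes on an arc of $\partial\Omega$. Indeed, otherwise the corresponding eigenfunction extends by zero across the arc to a solution, which is real analytic. In particular $\{f_1\neq0\}$ is open and dense in $\partial\Omega$, and $f_1f_2,\dots,f_1f_n$ are linearly independent.

We claim that for some $i,j$ the function $f_if_j-\delta_{ij}f_1^2$ is not in the span of $f_1f_2,\dots,f_1f_n$. If not, then the functions $f_l/f_1$, $1\leq l\leq n$, span a finite dimensional algebra on $\{f_1\neq0\}$. Then $f_2/f_1$ satisfies a polynomial equation with constant coefficients. So it is constant on an arc, which is impossible. Fix $i,j$ as in the claim.

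Let $\Omega_t$ be the image of $\Omega$ under $\mathrm{id}+\sum_{a=1}^nt_aX_a$, where the $X_a$ are smooth vector fields and $t$ is small. The eigenvalues of $\Omega_t$ near $\lambda$ have total multiplicity $n$. The sum of their eigenspaces has an orthonormal basis $e_1(t),\dots,e_n(t)$, smooth in $t$, with $e_l(0)=e_l$. Let $A(t)$ be the matrix of $-\triangle$ in this basis. Hadamard's formula (see \cite{H}) reads
$$\partial_{t_a}A_{lq}(0)=-\int_{\partial\Omega}f_lf_q\,X_a\cdot\nu.$$
By the claim, we can choose the $X_a$ so that
$$t\mapsto(A_{12},\dots,A_{1n},\,A_{ij}-\delta_{ij}A_{11})$$
is a local diffeomorphism at $t=0$. It sends $0$ to $0$. Hence there are arbitrarily small $t$ for which the first $n-1$ entries vanish and the last one does not. For such $t$, the function $e_1(t)$ is an eigenfunction and $A(t)$ is not a scalar matrix. So its eigenvalue has multiplicity less than $n$.
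\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\mathcal P_j$ be the property that $\lambda>j$ and that (\ref{univ}) holds with $(\lambda,e)$ in place of $(\lambda_j,e_j)$. It is stable.

Let $D\in\mathcal C$ and $r\geq2$. Choose $B$ so that $|W(kp)|\leq k^B$ near $\overline D$ for large $k$. Apply Proposition \ref{outer} with $N=2j+1$ and $w_c(p)=W(kp)$. Then $h_c+w_c$ is a Dirichlet eigenfunction of $D'$ with eigenvalue $k^2$. A point of $D'$ at distance at least $k^{-1/2}$ from $\partial D'$ has $d\geq k^{-1/2}/2$. So (\ref{small}) shows that this triple has the property $\mathcal P_j$.

Since $r$ and $m$ can be arbitrarily large, the domains obtained in this way are dense. We apply Lemma \ref{select} and intersect the resulting open dense sets over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\xi_1,\xi_2,\xi_3$ be unit vectors with sum zero, and let
$$W(p)=\sum_{i=1}^3\cos(\xi_i\cdot p)=-1+4\prod_{i=1}^3\cos\frac{\xi_i\cdot p}{2}.$$
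This function is periodic under the lattice $\{p:\xi_i\cdot p\in2\pi\mathbb Z\mbox{ for all }i\}$, which has covolume $8\pi^2/\sqrt3$. The lattice translates of the open hexagon $\{p:|\xi_i\cdot p|<\pi\mbox{ for all }i\}$ are disjoint. On each of them $W=3$ at the center and $W=-1$ on the boundary.

Take $\Omega$ and $e_j$ from Theorem \ref{th2}. After scaling by $\lambda_j^{-1/2}$, every hexagon in the region where (\ref{univ}) holds contains a nodal domain of $e_j$. So $e_j$ has at least
$$(1+o(1))\frac{\sqrt3}{8\pi^2}|\Omega|\lambda_j$$
nodal domains. By Weyl's law the index of $\lambda_j$ is $(1+o(1))|\Omega|\lambda_j/4\pi$. The quotient tends to $\sqrt3/2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
The property that $\lambda>j$ and that (\ref{doub}) holds on some disc is stable. By Lemma \ref{select} it suffices to realize it on a dense set of domains.

Let $D\in\mathcal C$, let $p_0$ be the center of a largest inscribed disc, and put $R=R(D)/2$. Take $h_c$ from Proposition \ref{outer} with $B=1$ and $N=3$. In polar coordinates on $\mathbb B_R(p_0)$ write
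$$h_c=\sum_{n\in\mathbb Z}a_n(c)J_{|n|}(k\varrho)e^{in\vartheta}.$$
Recall that $|J_n|\leq1$, $|J_n'|\leq1$ and $J_n(n)\geq c_0(1+n)^{-1/3}$ for $n\geq0$; see \cite{Wa}. Integrating over an interval to the right of $k\varrho=n$, we obtain
$$\int_0^RJ_n(k\varrho)^2\varrho\,d\varrho\geq C^{-1}k^{-2},\qquad 0\leq n\leq kR-1.$$
By (\ref{small}) and orthogonality, $|a_n(c)|\leq Ck^{-2}$ for $|n|\leq kR-1$. Hence
$$w_c=-\sum_{|n|\leq kR-1}a_n(c)J_{|n|}(k\varrho)e^{in\vartheta}$$
is a solution in $\mathbb R^2$ with $|w_c|\leq1$, and it is continuous in $c$.

Proposition \ref{outer} gives an eigenfunction $e=h_c+w_c$ of $D'$. Its gradient vanishes at $p_0$ to a finite order $n_0\geq kR-2$. As $\varrho\to0$, the ratio of the suprema of $|\nabla e|$ on $\mathbb B_{2\varrho}(p_0)$ and on $\mathbb B_\varrho(p_0)$ tends to $2^{n_0}$. Since $\frac12\log2>\frac14$, this limit exceeds $e^{kR(D')/4}$ for large $k$.
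\end{proof}

\section{Critical curves near the inner boundary}
In this section we construct the wave which carries the critical points. The essential feature of the next proposition is that the number $M$ is independent of $k$.

\begin{proposition}\label{inner}
Let $K\in\mathcal C$ have real analytic boundary. Let $G\supset\overline K$ be open, let $\mathbb B\supset\overline G$ be a disc, let $r\geq2$, and put $N=2r+30$. The following holds for all large $k$ and every integer $M\geq2$, with constants and a threshold for $k$ that do not depend on $M$.

For every solution $h$ in $G$ with $|h|\leq k^{-N}$, there are $K'\in\mathcal C$ and a solution $w$ in a neighborhood of $\overline{\mathbb B}\setminus K'$ such that:
\begin{enumerate}
\item $\partial K'$ is a normal graph over $\partial K$ with $C^r$ norm at most $C/k$, and $h+w=0$ on $\partial K'$.
\item There are $M$ closed topological discs in $G\setminus\overline{K'}$ with disjoint interiors. On the boundary of each one $h+w<1$. Inside each one $h+w$ has a nondegenerate local maximum with value greater than $1$.
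\item $|w|\leq C$ on $\mathbb B\setminus G$, and $w|_{\mathbb B\setminus G}$ depends continuously on $h$ in the uniform norms.
\end{enumerate}
\end{proposition}

The critical curve is not known in advance. We straighten it by a conformal map, which then becomes one of the unknowns.

Assume $0\in K$. Write $z=x+iy$ with $y\in\mathbb R/2\pi\mathbb Z$. Let $\phi_0$ map the half cylinder $\{x>0\}$ conformally onto $\mathbb C\setminus\overline K$, with $\{x=0\}$ corresponding to $\partial K$. Since $\partial K$ is analytic, $\phi_0$ extends conformally across $\{x=0\}$. Put
$$\Sigma_X=\{0<x<X\},\qquad Q_0=|\phi_0'|^2,\qquad L=\triangle+k^2Q_0,\qquad \rho=\frac{10}{k\min_{x=0}|\phi_0'|}.$$
Fix $X_0>1$ with $\overline{\mathbb B}\subset\overline K\cup\phi_0(\Sigma_{X_0})$.

For $X\in[X_0,X_0+1]$, let $\mathcal H^j$ be the space of real functions $V=\sum V_n(x)e^{iny}$ on $\Sigma_X$ for which
$$\|V\|_j=\sum_\pm\Big\|\sum_ne^{\pm\rho n}V_n(x)e^{iny}\Big\|_{H^j(\Sigma_X)}<\infty.$$
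These functions are holomorphic in $y$ for $|\im y|<\rho$, and the norm measures their values on $\im y=\pm\rho$. Hence $\mathcal H^j$ is an algebra for $j\geq2$, with a constant independent of $k$ and $X$. Let $\mathcal H^j_0$ be the subspace of functions vanishing at $x=0$ and $x=X$.

\begin{lemma}\label{res}
For every large $k$ there is $X\in[X_0,X_0+1]$ such that $L:\mathcal H^4_0\to\mathcal H^2$ is invertible and $\|L^{-1}\|\leq Ck^4$.
\end{lemma}

\begin{proof}
Let $\mu_j(X)$ be the Dirichlet eigenvalues of $\phi_0(\Sigma_X)$. The set $K$ is convex and contains $0$, and $\re\phi_0^{-1}$ has bounded gradient. Therefore
$$(1+c_0t)\,\phi_0(\Sigma_X)\subset\phi_0(\Sigma_{X+t})\qquad\mbox{for }X_0\leq X\leq X+t\leq X_0+1.$$
It follows that $\mu_j(X+t)\leq(1+c_0t)^{-2}\mu_j(X)$. So for $0<\gamma\leq1$ the set $\{X:|\mu_j(X)-k^2|\leq\gamma\}$ has diameter at most $C\gamma k^{-2}$. By Weyl's law for $\phi_0(\Sigma_{X_0+1})$, it is nonempty for at most $Ck^2$ indices $j$. If $\gamma$ is a small constant, some $X$ lies in none of these sets. For this $X$,
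\begin{equation}
\|V\|_{L^2}\leq C\|LV\|_{L^2},\qquad V\in\mathcal H^2_0. \label{L2}
\end{equation}

The Laplacian commutes with Fourier multipliers in $y$. So it is an isomorphism from $\mathcal H_0^{j+2}$ to $\mathcal H^j$, with uniform bounds. Consequently
\begin{equation}
\|V\|_{j+2}\leq C\|LV\|_j+Ck^2\|V\|_j,\qquad j=0,2. \label{ell}
\end{equation}
Separating the frequencies $|n|>C_1k$ from the others, we also have
$$\|V\|_0\leq(C_1k)^{-2}\|V\|_2+2e^{C_1k\rho}\|V\|_{L^2}.$$
Recall that $k\rho$ is a constant. For large $C_1$, this inequality, (\ref{L2}) and (\ref{ell}) give $\|V\|_2\leq Ck^2\|LV\|_0$. Then (\ref{ell}) gives $\|V\|_4\leq Ck^4\|LV\|_2$. Finally $L$ is a compact perturbation of $\triangle$, so its injectivity implies that it is onto.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inner}]
Fix $X$ as in Lemma \ref{res}.

\medskip\noindent\emph{Step 1. An approximate solution.}
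Let $t$ be the signed distance to $\partial K$, positive outside $K$, and let $s$ be the arclength parameter of the nearest point. Since $K$ is convex, $(s,t)$ are analytic coordinates on a neighborhood of $\mathbb C\setminus K$. Define analytic functions $a_0,\dots,a_N$ by the transport equations
$$2\partial_ta_j+a_j\triangle t=i\triangle a_{j-1},\qquad a_{-1}=0,$$
with $a_0=1$ and $a_j=i\re\partial_ta_{j-1}$, $j\geq1$, on $t=0$. Note that $a_0$ is positive. Put
\begin{equation}
a=\sum_{j=0}^Nk^{-j}a_j,\qquad w^0=\re(e^{ikt}a)-k^{-N}t\,\re\partial_ta_N(s,0). \label{wkb}
\end{equation}
Then $w^0=1$ and $\partial_tw^0=0$ on $\partial K$, and $(\triangle+k^2)(e^{ikt}a)=k^{-N}e^{ikt}\triangle a_N$.

Let $U^0=w^0\circ\phi_0$ and $\mathcal R=LU^0$. For $-\rho\leq x\leq X$ and complex $y$ with $|\im y|\leq\rho$, the imaginary part of $t\circ\phi_0$ is $O(1/k)$. Hence on this set
\begin{equation}
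|\partial^\alpha U^0|\leq C_\alpha k^{|\alpha|},\qquad|\partial^\alpha\mathcal R|\leq C_\alpha k^{|\alpha|+2-N}. \label{U0}
\end{equation}
On $x=0$ we have
\begin{equation}
U^0=1,\qquad\nabla U^0=0,\qquad U^0_{xy}=0,\qquad U^0_{xx}=\mathcal R-k^2Q_0. \label{data0}
\end{equation}

\medskip\noindent\emph{Step 2. The nonlinear equation.}
Given $V\in\mathcal H^4_0$, define
\begin{equation}
f(y)=\frac{V_x}{k^2Q_0-\mathcal R}\Big|_{x=0}=\sum_nf_ne^{iny},\qquad \xi(z)=f_0+2\sum_{n\geq1}f_{-n}e^{-nz}. \label{xi}
\end{equation}
By the trace theorem, $\sum(1+|n|)^5e^{2\rho|n|}|f_n|^2\leq C\|V\|_4^2$. Thus $\xi$ is holomorphic for $x>-\rho$, and $\re\xi=f$ on $x=0$. We identify $\xi$ with the vector field $(\re\xi,\im\xi)$. Then $\|\xi\|_3\leq C\|V\|_4$. Put $\phi=\phi_0+\phi_0'\xi$. We have
$$Q:=|\phi'|^2=Q_0+q_1+q_2,\qquad q_1=\dv(Q_0\xi),\qquad q_2=|(\phi_0'\xi)'|^2.$$

Choose $x_1\in(0,1)$ with $\phi_0(\overline{\Sigma_{2x_1}})\subset G$. Let $\chi(x)$ be smooth, with $\chi=0$ for $x\leq x_1/2$ and $\chi=1$ for $x\geq x_1$. Put
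$$P=\varepsilon(1-\chi)\cos My,\qquad g=-(2\chi'\partial_x+\chi'')(h\circ\phi).$$
Here $\varepsilon=\varepsilon(k,M)>0$ is so small that $\|P\|_4\leq k^{-N}$. This is the only place where $M$ enters the estimates. We look for a solution of
\begin{equation}
(\triangle+k^2Q)U=g\quad\mbox{in }\Sigma_X,\qquad U=U^0+\xi\cdot\nabla U^0+P+V. \label{Ueq}
\end{equation}
The term $\xi\cdot\nabla U^0$ accounts for the change of variables, as in Alinhac's good unknown \cite{A}. By (\ref{data0}) and (\ref{xi}), for every $V$ the function $U$ has the Cauchy data
\begin{equation}
U=1+\varepsilon\cos My,\qquad U_x=fU^0_{xx}+V_x=0\qquad\mbox{on }x=0. \label{data}
\end{equation}

Since $\xi$ is holomorphic, $\triangle(\xi\cdot\nabla U^0)=\dv(\xi\triangle U^0)$. Hence
$$L(\xi\cdot\nabla U^0)+k^2q_1U^0=\dv(\mathcal R\xi).$$
Therefore (\ref{Ueq}) is equivalent to $LV=\mathcal N(V)$, where
$$\mathcal N(V)=g-\mathcal R-LP-\dv(\mathcal R\xi)-k^2q_2U^0-k^2(q_1+q_2)(\xi\cdot\nabla U^0+P+V).$$

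\medskip\noindent\emph{Step 3. Contraction.}
We work in the ball $\|V\|_4\leq k^{-N/2}$. Consider $g$ first. By interior analytic estimates on the scale $1/k$, for any fixed $C_1$ the solution $h$ extends holomorphically to the complex $C_1/k$-neighborhood of a given compact subset of $G$. There its derivatives of order $j$ are at most $Ck^j\sup|h|$. On the support of $\chi'$, all derivatives of $\xi$ are $O(\|V\|_4)$, also for $|\im y|\leq\rho$. So $\|g\|_2\leq Ck^3\sup|h|$, and $V\mapsto g\in\mathcal H^2$ has Lipschitz constant at most $Ck^{4-N}$.

The other terms of $\mathcal N$ are polynomial in $V$, and they contain at most one derivative of $\xi$. The algebra property and (\ref{U0}) give
$$\|\mathcal N(0)\|_2\leq Ck^{4-N},\qquad\|\mathcal N(V)-\mathcal N(V')\|_2\leq Ck^{5-N/2}\|V-V'\|_4.$$
Since $N>20$, Lemma \ref{res} shows that $L^{-1}\mathcal N$ is a contraction of the ball for large $k$. Its fixed point $V$ solves (\ref{Ueq}) and depends continuously on $h$.

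By (\ref{xi}), on $\{-3\rho/4\leq x\leq X\}$ we have
\begin{equation}
|\partial^\alpha(\phi-\phi_0)|\leq C_\alpha k^{|\alpha|-N/2}. \label{phi}
\end{equation}
In particular $\phi$ is a conformal embedding of this set.

\medskip\noindent\emph{Step 4. Continuation across the critical curve.}
On $\{|x|<\rho\}$ we solve the Cauchy problem
$$(\triangle+k^2Q)H=S:=-\mathcal R-k^2(q_1+q_2)U^0,\qquad H|_{x=0}=\varepsilon\cos My,\quad H_x|_{x=0}=0.$$
For the Fourier coefficients in $y$ it reads
\begin{equation}
H_n(x)=H_n(0)\cosh nx+\int_0^x\frac{\sinh n(x-x')}{n}\,(S-k^2QH)_n(x')\,dx', \label{duh}
\end{equation}
with kernel $x-x'$ when $n=0$. We use the norms
$$[H]_x=\sum_n|H_n(x)|e^{(\rho-|x|)|n|},$$
which are submultiplicative. By (\ref{U0}) and (\ref{xi}),
$$[Q]_x\leq C,\qquad [S]_x\leq Ck^{3-N/2},\qquad [H]_0\leq Ck^{-N}.$$
The kernel in (\ref{duh}) is at most $|x-x'|e^{|n||x-x'|}$ in absolute value, and $|x-x'|=|x|-|x'|$ on the interval of integration. So (\ref{duh}) is a Volterra equation in these norms, with kernel bounded by $Ck^2|x-x'|$. As $k\rho$ is a constant, successive approximation gives a solution with $[H]_x\leq Ck^{1-N/2}$. Interior elliptic estimates on the scale $1/k$, together with (\ref{U0}) and (\ref{phi}), give
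\begin{equation}
\|H\|_{C^r(\{|x|\leq\rho/2\})}\leq Ck^{r+1-N/2}\leq k^{-2}. \label{Hs}
\end{equation}

For small $x>0$, the functions $U$ and $U^0+H$ solve the same homogeneous equation, and they have the same Cauchy data (\ref{data}). Their difference extends by zero to a solution across $x=0$. It is analytic because $Q$ is, so it vanishes. Thus $U$ continues to $\{-\rho<x<X\}$, and $U=U^0+H$ for $|x|<\rho$.

Define $w$ on $\phi(\{-\rho/2<x<X\})$ by
$$w\circ\phi=U-(1-\chi)\,h\circ\phi.$$
By (\ref{Ueq}) and the definition of $g$, the function $w$ is a solution. Near $\partial K$ we have $h+w=U\circ\phi^{-1}$. On $\mathbb B\setminus G$ we have $w=U\circ\phi^{-1}$, and (3) follows from Step 3.

\medskip\noindent\emph{Step 5. The nodal curve and the maxima.}
By the choice of $\rho$, the set $\phi_0(\{|x|\leq\rho/2\})$ contains $\{|t|\leq4/k\}$. There (\ref{wkb}) and (\ref{Hs}) give
$$U\circ\phi_0^{-1}=|a|\big(\cos(kt+\arg a)+E\big),\qquad \|\arg a\|_{C^r}+\|E\|_{C^r}\leq C/k.$$
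This function vanishes where
$$t=-k^{-1}\Big(\frac\pi2+\arg a+\arcsin E\Big).$$
By the implicit function theorem, the last equation defines a smooth closed curve $t=t(s)<0$ with $\|t\|_{C^r}\leq C/k$. Let $\partial K'$ be its image under $\phi\circ\phi_0^{-1}$. Then (1) follows from (\ref{phi}).

By (\ref{U0}), (\ref{data0}) and (\ref{Hs}), we have $U_{xx}\leq-c_0k^2$ for $|x|\leq c_0/k$, if $c_0$ is small. By (\ref{data}), the points $(0,2\pi j/M)$, $0\leq j<M$, are critical points of $U$. At these points
$$U=1+\varepsilon,\qquad U_{xx}<0,\qquad U_{xy}=0,\qquad U_{yy}=-\varepsilon M^2<0.$$
So they are nondegenerate maxima. Consider the rectangles
$$|x|\leq c_0/k,\qquad|y-2\pi j/M|\leq\pi/M.$$
By (\ref{data}) and concavity in $x$, we have $U\leq1-\varepsilon$ on the sides where $y$ is constant. On the other two sides $U\leq1+\varepsilon-c_0^3/2<1$. For small $c_0$ the images of the rectangles under $\phi$ lie in $G\setminus\overline{K'}$. This proves (2).
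\end{proof}

\section{Lower bounds for critical sets}
We now combine the constructions at the two boundary curves. Each of them disturbs the other, and this is why Proposition \ref{outer} was stated for families of waves.

\begin{proof}[Proof of Theorem \ref{th1}]
After enlarging $\omega$ we may assume that it is continuous. Say that a triple $(\Omega,\lambda,e)$ has the property $\mathcal P_j$ if $\lambda>j$ and there are more than $\omega(\lambda)$ closed topological discs in $\Omega$ with disjoint interiors, such that $e<1$ on the boundary of each disc and $e$ has a nondegenerate local maximum with value greater than $1$ inside each disc. This property is stable. It implies both conclusions of the theorem for $e$. By Lemma \ref{select} and Baire's theorem, it suffices to realize $\mathcal P_j$ on a dense subset of $\mathcal A$.

Let $D\setminus\overline K\in\mathcal A$ and $r\geq2$. Approximating the support function of $K$ by trigonometric polynomials, we may assume that $\partial K$ is analytic. Choose an open set $G$ with $\overline K\subset G\Subset D$, and a disc $\mathbb B\supset\overline D$. Take $h_c$, $c\in\mathcal Q$, from Proposition \ref{outer} with $B=1$ and $N=2r+30$. Fix $m$ so large that $k=k_m$ satisfies $k^2>j$, both propositions apply, and
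$$G\subset\{d\geq k^{-1/2}/2\},\qquad\{|d|<1/k\}\subset\mathbb B\setminus G.$$
Then choose an integer $M>\omega(k^2)+1$.

By (\ref{small}), Proposition \ref{inner} applies to each $h_c$. It gives domains $K'_c$ and solutions $w_c$. On $\{|d|<1/k\}$ the functions $w_c$ are bounded by $C\leq k$ and depend continuously on $c$. So Proposition \ref{outer} gives $c\in\mathcal Q$ and $D'$ such that $e=h_c+w_c$ vanishes on $\partial D'$. By Proposition \ref{inner}, it also vanishes on $\partial K_c'$.

Thus $e$ is a Dirichlet eigenfunction of $D'\setminus\overline{K'_c}$ with eigenvalue $k^2$, and this triple has the property $\mathcal P_j$. The two boundary curves are within $C/k$ of $\partial D$ and $\partial K$ in $C^r$. Since $r$ and $k$ can be arbitrarily large, these domains are dense in $\mathcal A$.
\end{proof}

\section{Construction of the whispering gallery modes}
The following is the classical boundary layer expansion; compare \cite{BB}.

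\begin{proof}[Proof of Lemma \ref{wg}]
Let $\kappa(s)>0$ be the curvature of $\partial D$, and let $J=1-\kappa d$. Near the boundary,
$$\triangle=\partial_d^2-\kappa J^{-1}\partial_d+J^{-2}\partial_s^2+\kappa'd\,J^{-3}\partial_s.$$
Put
$$\varepsilon=\Big(\frac{2\pi m}{|\partial D|}\Big)^{-1/3},\qquad t=\varepsilon^{-2}d,\qquad S=\varepsilon^{-3}s+\varepsilon^{-1}\theta(s),$$
where $\theta$ is a real periodic function to be chosen. Then $e^{iS}$ is periodic. Expanding the powers of $J=1-\varepsilon^2\kappa t$, we find
\begin{equation}
\varepsilon^4e^{-iS}\triangle e^{iS}\sim-\varepsilon^{-2}+\sum_{l\geq0}\varepsilon^lP_l,\qquad P_0=\partial_t^2-2\kappa t-2\theta',\qquad P_1=2i\partial_s. \label{exp}
\end{equation}
The $P_l$ are differential operators whose coefficients are polynomial in $t$ and smooth in $s$. In a fixed collar of $\partial D$, the coefficients of the remainders in (\ref{exp}) are bounded by the corresponding power of $\varepsilon$ times a polynomial in $|t|$. The same holds for their derivatives.

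Let $\mathcal S$ be the space of smooth functions of $s\in\partial D$ and $t\geq-1$ which decay rapidly as $t\to\infty$, together with all derivatives. We construct $A_j\in\mathcal S$ with $A_j(s,0)=0$ and constants $\mu_j$ such that
\begin{equation}
\sum_{l=0}^j(P_l+\mu_l)A_{j-l}=0,\qquad j\geq0. \label{rec}
\end{equation}

Let $-\alpha$ be the first zero of the Airy function. The Dirichlet operator $-\partial_t^2+2\kappa t$ on $(0,\infty)$ has the simple lowest eigenvalue $\alpha(2\kappa)^{2/3}$. Its eigenfunction is a multiple of $\mathrm{Ai}((2\kappa)^{1/3}t-\alpha)$. Let $A_0$ be the multiple with
$$\int_0^\infty A_0^2\,dt=1,\qquad \partial_tA_0(s,0)>0.$$
Let $\mu_0$ be the mean of $\alpha(2\kappa)^{2/3}$ over $\partial D$, and define $\theta$ by $2\theta'=\mu_0-\alpha(2\kappa)^{2/3}$. Then $\theta$ is periodic and $(P_0+\mu_0)A_0=0$.

For $\Psi\in\mathcal S$, the problem $(P_0+\mu_0)A=\Psi$, $A(s,0)=0$, has a solution in $\mathcal S$ precisely when $\int_0^\infty\Psi A_0\,dt=0$ for all $s$. The solution is unique up to adding $\gamma(s)A_0$. Indeed, scaling in $t$ reduces this to the Fredholm alternative for one fixed Airy operator, and the differential equation continues the solution to $-1\leq t\leq0$.

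Since $\int_0^\infty A_0\,\partial_sA_0\,dt=0$, equation (\ref{rec}) for $j=1$ is solvable with $\mu_1=0$. Suppose that (\ref{rec}) has been solved up to some $j\geq1$. We may still add $\gamma_j(s)A_0$ to $A_j$. The solvability condition for the next equation then has the form
$$2i\gamma_j'+\mu_{j+1}=G_j(s),$$
where $G_j$ is a known smooth periodic function. It has a periodic solution $\gamma_j$ if $\mu_{j+1}$ is the mean of $G_j$. This completes the induction.

By Borel's lemma, choose $A\sim\sum\varepsilon^jA_j$ in $\mathcal S$ with $A(s,0)=0$, and $\mu\sim\sum\varepsilon^j\mu_j$. Let $\zeta_0(d)$ be a fixed cutoff which equals $1$ near $\partial D$ and is supported in the collar. Set
$$\mathcal U=\varepsilon^2\zeta_0(d)e^{iS}A(s,\varepsilon^{-2}d),\qquad\Lambda=\varepsilon^{-6}+\varepsilon^{-4}\mu.$$
By (\ref{exp}), (\ref{rec}) and the rapid decay of $A$, we have $(\triangle+\Lambda)\mathcal U=O(m^{-\infty})$ with all derivatives on $\{d\geq-\varepsilon^2\}$. Also $\mathcal U=0$ on $\partial D$, and $\|\mathcal U\|_{L^2(D)}$ is comparable to $\varepsilon^3$. Green's formula then shows that $\im\Lambda=O(m^{-\infty})$. Define
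$$k=\sqrt{\re\Lambda}=\varepsilon^{-3}(1+O(\varepsilon^2)),\qquad u^0=\re\mathcal U.$$

Since $3/k<\varepsilon^2$, property (1) holds. If $d\geq k^{-1/2}/2$, then $t\geq c_0k^{1/6}$, which gives (2). For $|\tau|\leq1$ we have
$$ku^0=\tau F,\qquad F=\re\big(e^{iS}A/t\big),\qquad t=\frac{\tau}{k\varepsilon^2}.$$
Here $A/t$ is smooth with uniform bounds, $k\varepsilon^2\to\infty$, and $dS/d\sigma=1+O(\varepsilon^2)$ with uniformly bounded derivatives. So each derivative of $F$ in $(\sigma,\tau)$ is uniformly bounded. Finally, $\partial_tA(s,0)=\partial_tA_0(s,0)+O(\varepsilon)$ in $C^1$. Hence (3) holds with $b=|\partial_tA(s,0)|$ and $\Theta=S+\arg\partial_tA(s,0)$.
\end{proof}

\end{document}
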